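\documentclass{article}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\ee}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Ot}{\tilde{\mathcal{O}}}
\newcommand{\MM}{\mathrm{MM}}
\newcommand{\Ex}{\mathrm{Ex}}
\newcommand{\Vol}{\mathrm{vol}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Lang}{\mathcal{L}}

\begin{document}
\title{Approximating the volume of unions of high-dimensional boxes
below the Karp--Luby--Madras bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how fast the volume of a union of $n$ axis-parallel boxes in $\R^d$
can be approximated within a factor $1\pm\ee$. Except in small dimensions, the
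best known runtime is the $\Oh(nd/\ee^2)$ of Bringmann and Friedrich. We show
that, up to a factor $d^{\Oh(1)}(n/\ee)^{\eta}$ for any fixed $\eta>0$, the
problem is no harder than multiplying a $\frac1\ee\times n$ matrix by an
$n\times\frac1\ee$ matrix. With the same overhead this gives runtime
$n/\ee^{\omega-1}+n^{\omega-2}/\ee^2$, where $\omega$ is the exponent of matrix
multiplication. Together with a second algorithm, it improves the old bound by
a polynomial factor in every dimension whenever $\ee=n^{-\Theta(1)}$.

For subcubes of $\{0,1\}^d$ no matrix multiplication is needed. We approximate
the number of satisfying assignments of a DNF formula $\Phi$ with $n$ terms in
time $\Ot(|\Phi|+n/\ee+1/\ee^2)$, where the classical bound is
$\Oh(|\Phi|/\ee^2)$.
\end{abstract}

\section{Introduction}

Does one have to spend $1/\ee^2$ steps on every box in order to estimate the
volume of a union of $n$ boxes up to a relative error $\ee$? Computing this
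volume for axis-parallel boxes in $\R^d$ is \emph{Klee's measure problem} (KMP).
It contains the hypervolume indicator and the weighted counting problem for DNF
formulas, and it is \#P-hard if $d$ is part of the input~\cite{BF}.

In 1989, Karp, Luby and Madras~\cite{KLM} approximated the size of a union of
$n$ finite sets with $\Oh(n/\ee^2)$ size, sample and membership queries.
Bringmann and Friedrich~\cite{BF} extended this to bodies in $\R^d$ with
inexact oracles and obtained an FPRAS for KMP with runtime $\Oh(nd/\ee^2)$.
In 2025, Bringmann, Larsen, Nusser, Rotenberg and Wang~\cite{BLNRW} proved that
$\Omega(n/\ee^2)$ queries are necessary, so a faster algorithm has to look
inside the bodies. They also gave such an algorithm for KMP in constant
dimension, with runtime $\Oh((n+\ee^{-2})\log^{2d+1}n)$. This bound is
superpolynomial already for $d=\log n$. Streaming and dynamic
algorithms~\cite{MVC,BBCW} spend at least $\ee^{-2}$ steps per body, and so do
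the known DNF counters, including those based on hashing~\cite{MSV} and on lazy
sampling~\cite{BHS}. To our knowledge, the term $n/\ee^2$ has not been improved
in high dimensions, not even for DNF formulas; see also the account
in~\cite{BBCW}.

\subsection*{Our results}

Let $\MM(s,m)$ be the time needed to multiply an $s\times m$ by an $m\times s$
matrix of word-sized integers. We give three randomized algorithms, each of
which returns an $\ee$-approximation with probability at least $\frac34$.
\begin{itemize}
\item For every $\eta>0$ there is a constant $C$ such that KMP can be
approximated in time $\Oh\big(d^C(n/\ee)^\eta\,\MM(1/\ee,n)\big)$
(Theorem~\ref{thm:main}). This is our main result.
\item KMP can also be approximated in time $\Oh(nd\,\ee^{-2}p^{-0.06}\log n)$,
where $p=\min\{n,d,1/\ee\}$ (Theorem~\ref{thm:high}). For $\ee=n^{-\Theta(1)}$
the two algorithms together beat $nd/\ee^2$ by a power of $n$ for all $d$
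(Corollary~\ref{cor:all}).
\item The satisfying assignments of a DNF formula with $n$ terms and $|\Phi|$
literal occurrences can be counted approximately in time
$\Ot(|\Phi|+n/\ee+1/\ee^2)$ (Theorem~\ref{thm:dnf}).
\end{itemize}
We have $\omega<2.372$~\cite{ADVXXZ}, and a recent preprint gives
$\omega\le9/4$~\cite{OAI}. For example, for $\ee=1/n$ and $d=n^{o(1)}$ the
runtime drops from $n^{3+o(1)}$ to $n^{\omega+o(1)}$ for boxes and to
$n^{2+o(1)}$ for DNF formulas. We do not reach the almost linear bound
$d^{\Oh(1)}(n+\ee^{-2})^{1+o(1)}$ in general, and the constants in
Theorem~\ref{thm:main} are far too large for practical use.

Several ingredients have earlier sources. Sorting boxes by shape is the idea
of~\cite{BLNRW}. Our clustering combines it with locality-sensitive
hashing~\cite{IM} and low-diameter decompositions~\cite{LS,MN}. The signed
weights in Lemma~\ref{lem:words} are a randomized form of Smolyak's sparse
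grids~\cite{Smo}. Identity~\eqref{eq:expand} is the Richardson iteration used
for weighted pseudorandom generators~\cite{CDRST,PV}. Pairwise independent
samples with a product structure were used for Boolean matrix products
in~\cite{ACP}, and hashing followed by sparse recovery was used for unions
in~\cite{BBCW}. Lemma~\ref{lem:list} extends the hashing of sparse matrix
products~\cite{ABFK} and uses the moment test of~\cite{BFN}.

We work on a real RAM with floor, $\ln$, $\exp$ and uniform random reals at
unit cost. Throughout, $0<\ee<1$, and $\Lambda$ is the least integer that
exceeds both $100nd/\ee$ and a sufficiently large constant. Words have
$\Theta(\log\Lambda)$ bits, and $\Ot$ hides powers of $\log\Lambda$. Taking the
median of $\Oh(\log\Lambda)$ runs lowers a failure probability of $\frac14$ to
any inverse power of $\Lambda$. We use that $\MM(s,m)\ge sm+s^2$ and that
$\MM(as,bm)=\Oh(a^2b\,\MM(s,m))$ for $a,b\ge1$.

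\section{Unions of boxes}

In this section we first show that approximating KMP with high precision
contains an exact covering problem. We then describe and analyze the main
algorithm, and finally treat very high dimensions. The input boxes
$B_1,\dots,B_n$ have positive volume, and $U$ is the volume of their union. We
write $U(\C)$ for the volume of the union of a family $\C$.

\subsection{Complexity of precise approximation}

\begin{prop}\label{prop:hard}
Given $A_1,\dots,A_n\subseteq[m]$ and $1\le t\le m$, the number of $t$-subsets
of $[m]$ that lie in no $A_i$ can be computed exactly from two
$\ee$-approximations of KMP with $d=m$, at most $n+m^t$ boxes, and
$\ee=m^{-t}/12$.
\end{prop}
\begin{proof}
For $A\subseteq[m]$ let $B_A$ have the side $[0,1+1/m]$ in the coordinates of
$A$ and the side $[0,1]$ elsewhere. The points of $B_{[m]}$ that exceed $1$
exactly in the coordinates of $T$ form a cell of volume $m^{-|T|}$, which lies
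in $B_A$ if and only if $T\subseteq A$. Add to the boxes $B_{A_i}$ either all
$B_T$ with $|T|=t$ or all $B_T$ with $|T|=t-1$. The volumes of the two unions
differ by $m^{-t}$ times the desired number. Both are below $3$, so rounding
recovers this number.
\end{proof}

For even $t$, the natural algorithm for this covering problem multiplies an
$m^{t/2}\times n$ by an $n\times m^{t/2}$ matrix. Matrix products are therefore
a natural tool for KMP, although the proposition is not a lower bound.

\subsection{Approximation algorithm for boxes}

Split the coordinates into two halves and sample $1/\ee$ points for each half.
This gives a grid of $1/\ee^2$ points. Each box meets the grid in a
combinatorial rectangle, so one matrix product finds all covered points.

There are two obstacles. First, the grid points are strongly correlated: if the
union depends on only one half of the coordinates, the error is about
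$\sqrt\ee$ and not $\ee$. We repair this by combining many grids with positive
and negative signs. Second, the union may fill only a tiny part of any bounding
box. We therefore use periodic samples whose period fits the shape of the
boxes, and we store the resulting huge grids implicitly.

\begin{definition}
A \emph{word graph} $G$ of depth $t$ is a directed multigraph with vertex layers
$V_0,\dots,V_t$, where $|V_0|=|V_t|=1$. Every edge leads from one layer to the
next and carries a letter. We write $\Lang(G)$ for the set of words spelled by
the paths from $V_0$ to $V_t$.
\end{definition}

The algorithm has four steps.
\begin{enumerate}
\item Cluster the boxes by shape and rescale each cluster, so that all boxes
become roughly unit cubes (Lemma~\ref{lem:cluster}).
\item Write the volume of each resulting instance, up to a tiny error, as a
signed sum of $d^{\Oh(1)}$ point counts in periodic grids
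(Lemma~\ref{lem:grid}).
\item Encode the covered points of each grid as the words of a word graph that
has constant depth and not many more than $n$ edges (Lemma~\ref{lem:encode}).
\item Thin out these words until about $1/\ee^2$ remain, and list the remaining
words by matrix multiplication (Lemmas~\ref{lem:list} and~\ref{lem:words}).
\end{enumerate}

\subsection{Analysis of the algorithm}

\begin{theorem}\label{thm:main}
For every $\eta>0$ there are a constant $C$ and an algorithm that returns
$\tilde U$ with $\Pr[(1-\ee)U\le\tilde U\le(1+\ee)U]\ge\frac34$ in time
\[
\Oh\big(d^C(n/\ee)^\eta\,\MM(1/\ee,n)\big).
\]
In particular, for every $\eta>0$ there is a $C$ such that time
$\Oh\big(d^C(n/\ee)^\eta(n\ee^{1-\omega}+n^{\omega-2}\ee^{-2})\big)$ suffices.
\end{theorem}

The second bound follows from the first by cutting the matrices into square
blocks of side $\min\{n,\lceil1/\ee\rceil\}$. We begin the proof with Step~4.

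\paragraph{Counting words}
Here the depth $t$ is constant, and $E$, $N$ and $1/\delta$ are at most
$\Lambda^{\Oh(1)}$.

\begin{lem}\label{lem:list}
Given a word graph $G$ with $E$ edges and a number $N$, one can either list
$\Lang(G)$ or report failure in time $\Ot(\MM(\sqrt N,E))$. If
$|\Lang(G)|\le N$, failure has probability at most $0.01$.
\end{lem}
\begin{proof}
Rename the letters to lie in $[E]$, and let $c(x)$ be the number of paths that
spell $x$. We maintain a set of found words together with their values $c(x)$,
and we fail if there are more than $N$ of them. Let $T$ be the set of words of
$\Lang(G)$ not yet found. We can test $T=\emptyset$ by comparing the sum of the
found values with the total number of paths.

A \emph{trial} with powers of two $m_1,\dots,m_t\ge2$ picks independent
uniformly random functions $h_r\colon[E]\to[m_r]$ and sends $x$ to the cell
$(h_1(x_1),\dots,h_t(x_t))$. There are $m=\prod_rm_r$ cells. For each cell and
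each $r$ we compute the sums of $c(x)$, $c(x)x_r$ and $c(x)x_r^2$ over the words
$x\in T$ in the cell. By the equality case of the Cauchy--Schwarz inequality,
the cell holds exactly one word of $T$ if and only if $\sum c(x)>0$ and
\[
\textstyle\big(\sum c(x)\big)\big(\sum c(x)x_r^2\big)=\big(\sum c(x)x_r\big)^2
\qquad\text{for all }r.
\]
In that case the sums reveal the word and its value.

To compute such a table, replace every edge of layer $r$ with letter $y$ by a
path that spells the bits of $h_r(y)$. The factor $y$ or $y^2$, if needed, is a
weight on the first edge of this path. The new graph has $\log_2m$ layers with
at most $E$ edges each. Cut it in the middle. In time $\Ot(E\sqrt m)$, dynamic
programming finds for every cut vertex and every bit string the total weight of
the half paths that spell this string, on both sides of the cut. The sums over
all of $\Lang(G)$ are the entries of the product of these two matrices. Then we
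subtract the found words. A trial thus takes time $\Ot(\MM(\sqrt m,E)+N)$.

Let $\beta=1+\lfloor\log_2E\rfloor$, and let $A$ be the least power of two with
$A\ge2^{t+2}\beta^t$. A \emph{phase} runs, with the same $T$, one trial with
$m_r=A\delta_r$ for each tuple of powers of two $1\le\delta_r\le E$ with
$\prod_r\delta_r\le N$. It takes time $\Ot(\MM(\sqrt N,E))$. We claim that for
$1\le|T|\le N$ a phase finds at least $|T|/(2\beta^t)$ words in expectation.
Then $\lceil2\beta^t\ln(100N)\rceil$ phases bring $\Ex|T|$ down to $0.01$, which
proves the lemma.

Consider the trie of $T$. For $r=t,t-1,\dots,1$, classify the remaining words by
$\lfloor\log_2\deg\rfloor$, where $\deg$ is the current number of children of
their ancestor at depth $r-1$, and keep only the largest class. Each step
deletes whole subtrees, so it does not change the degrees treated before. We
obtain $T_0\subseteq T$ with $|T_0|\ge|T|/\beta^t$ and powers of two $\delta_r$
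such that all degrees at depth $r-1$ in the trie of $T_0$ lie in
$[\delta_r,2\delta_r)$. Hence $\prod_r\delta_r\le|T_0|\le N$, and the phase
contains a trial for this tuple.

Fix $y\in T$ and $\emptyset\ne J\subseteq[t]$. At most
$\prod_{r\in J}2\delta_r$ words of $T_0$ differ from $y$ exactly in the
positions of $J$, and each shares the cell of $y$ with probability
$\prod_{r\in J}1/m_r$. Summing over $y$ and $J$, the expected number of words of
$T_0$ that share their cell with another word of $T$ is at most
$|T|\cdot2^t\cdot2/A\le|T_0|/2$. This proves the claim.
\end{proof}

The next lemma is the usual search for the right sampling rate. We state it for
signed weights and use it again in Section~\ref{sec:dnf}.

\begin{lem}\label{lem:level}
Let $|X|\le2^\kappa$, $H\ge1$, $0<\delta<1$ and $N=2\cdot10^4H^2/\delta^2$. For
$k=0,\dots,\kappa$ let $X_k\subseteq X$ be random with
$\Pr[x\in X_k]\le H2^{-k}$. Let $w_k(x)$, $x\in X$, be pairwise uncorrelated
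weights with mean $1$ and variance at most $H2^k$ that vanish outside $X_k$, and
let $w_0\equiv1$. Suppose that a procedure lists $X_k$ or fails, and that it
fails with probability at most $0.01$ whenever $|X_k|\le N$. Then with
probability at least $0.9$ it succeeds for some $k$, and for the least such $k$
the sum $\sum_xw_k(x)$ is a $\delta$-approximation of $|X|$.
\end{lem}
\begin{proof}
Let $k^*\ge0$ be minimal with $2^{k^*+1}>\delta^2|X|/(100H)$. Then
$k^*\le\kappa$ and $\Ex|X_{k^*}|\le N/100$, so the procedure succeeds for $k^*$
with probability at least $0.98$. The sum for $k=0$ is exact. By Chebyshev's
inequality, some sum with $1\le k\le k^*$ is inaccurate with probability at most
$\sum_{k=1}^{k^*}H2^k/(\delta^2|X|)\le0.02$.
\end{proof}

\begin{lem}\label{lem:words}
For a word graph $G$ with $E$ edges, a $\delta$-approximation of $|\Lang(G)|$
can be computed with probability at least $0.9$ in time
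$\Ot(\MM(1/\delta,E))$.
\end{lem}
\begin{proof}
For each layer $r$ and letter $y$ draw an independent level $\lambda_r(y)$ with
$\Pr[\lambda_r(y)=b]=2^{-b}$ for $b\ge1$. Define
\[
\Delta_b(\lambda)=\begin{cases}
0&\text{if }\lambda<b,\\ 2^{b-1}&\text{if }\lambda=b,\\
-2^{b-1}&\text{if }\lambda>b.\end{cases}
\]
Then $\sum_{b\ge1}\Delta_b(\lambda)=1$ for every $\lambda\ge1$. For a random
level we have $\Ex[\Delta_b]=0$ and $\Ex[\Delta_b^2]=2^{b-1}$. Moreover
$\Ex[\Delta_b\Delta_{b'}]=0$ for $b<b'$, since $\Delta_b$ is constant where
$\Delta_{b'}\neq0$. For $x\in X=\Lang(G)$ put
\[
w_k(x)=1-\sum_{\substack{b_1,\dots,b_t\ge1\\ b_1+\dots+b_t\le k}}\
\prod_{r=1}^t\Delta_{b_r}(\lambda_r(x_r)),
\qquad
X_k=\Big\{x\in X:\sum_r\lambda_r(x_r)>k\Big\}.
\]
If $x\notin X_k$, the sum contains all nonzero products and therefore equals
$1$, so $w_k(x)=0$. The weights have mean $1$ and, by orthogonality, variance at
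most $k^t2^k$. If $x_r\ne x'_r$, then every term of $(w_k(x)-1)(w_k(x')-1)$ has
exactly one factor that depends on $\lambda_r(x_r)$, and this factor has mean
zero. So the weights are pairwise uncorrelated. Finally, $\Pr[x\in X_k]$ is the
probability of fewer than $t$ tails in $k$ coin flips, which is at most
$(k+1)^t2^{-k}$.

Thus Lemma~\ref{lem:level} applies with $\kappa=\lceil t\log_2E\rceil$ and
$H=(\kappa+1)^t$. Equip the vertices of $G$ with a counter for the sum of the
levels, capped at $k+1$. This gives a word graph for $X_k$ with at most $(k+2)E$
edges, and Lemma~\ref{lem:list} provides the listing procedure.
\end{proof}

\paragraph{Clustering by shape}
The \emph{shape} of a box with side lengths $\ell_1,\dots,\ell_d$ is the vector
$(\ln\ell_1,\dots,\ln\ell_d)$. Let $\sigma(B,B')$ be the $\ell_1$-distance
between the shapes of $B$ and $B'$. Then
\begin{equation}\label{eq:overlap}
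\Vol(B\cap B')\le\prod_j\min\{\ell_j,\ell_j'\}
=\sqrt{\Vol(B)\Vol(B')}\,e^{-\sigma(B,B')/2}.
\end{equation}

\begin{lem}\label{lem:cluster}
Let $2\le q\le\log_2\Lambda$ be an integer. In time $\Ot(nd\Lambda^{2/q})$ one
can compute $R=\Ot(\Lambda^{1/q})$ \emph{rounds}. Each round consists of
disjoint families $\C$ of input boxes, called \emph{clusters}. Each cluster has
a subfamily $\C'\subseteq\C$ and an input box $B_\C$ as its center. With
probability at least $0.99$ the following holds.
\begin{enumerate}
\item[(i)] The sum of $U(\C)-U(\C')$ over all clusters of all rounds differs
from $U$ by at most $\Lambda^{-3}U$.
\item[(ii)] In every round, $\sum_\C U(\C)\le2U$.
\item[(iii)] Every $B\in\C$ satisfies $\sigma(B,B_\C)\le288q^2\ln\Lambda$.
\end{enumerate}
\end{lem}
\begin{proof}
In each coordinate, sort the $n$ shapes and cut each gap, of length $g$ say,
independently with probability $1-e^{-g/(12q)}$. Boxes that are separated by no
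cut form a \emph{bucket}. Two boxes share a bucket with probability
$e^{-\sigma/(12q)}$. Repeat this $R_0=\lceil4\Lambda^{1/q}\ln\Lambda\rceil$
times, and call two boxes \emph{adjacent} if they share some bucket. By a union
bound, with probability at least $1-2\Lambda^{-2}$ all pairs with
$\sigma\le12\ln\Lambda$ are adjacent and no pair with $\sigma>72q\ln\Lambda$ is.
Assume this. Let $Y$ be the set of points that lie in two non-adjacent boxes.
By~\eqref{eq:overlap}, $\Vol(Y)\le n^2\Lambda^{-6}U$.

Let $N_r(B)$ be the ball of radius $r$ around $B$ in the adjacency graph. Draw
$R_0$ random orders of the boxes. There is one round for each order and each
$r\in\{2,6,\dots,4q-2\}$. In this round the \emph{label} of $B$ is the first box
of $N_r(B)$. We call $B$ \emph{safe} if the first box of $N_{r+2}(B)$ lies in
$N_{r-2}(B)$. In that case all boxes of $N_2(B)$ have the same label. For each
$B$, one of the $q$ radii satisfies $|N_{r+2}(B)|\le n^{1/q}|N_{r-2}(B)|$, and
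for this radius $B$ is safe with probability at least $n^{-1/q}$. Hence with
probability at least $1-\Lambda^{-3}$ every box is safe in some round. Number
the rounds, and let $\rho(B)$ be the first round in which $B$ is safe.

For a round $\rho$ and a label, the \emph{kernel} consists of the boxes $B$ with
this label and $\rho(B)=\rho$. Let $\C'$ consist of the boxes $B'$ with
$\rho(B')>\rho$ that are adjacent to a box of the kernel. Let $\C$ be the union
of the kernel and $\C'$, and let $B_\C$ be the label. All boxes of $\C$ and all
their neighbors have the label $B_\C$. This gives~(iii), since $r\le4q$. It also
shows that different clusters of a round are disjoint and non-adjacent. So a
point outside $Y$ is covered by at most one cluster per round, which gives~(ii).

For~(i), we count the clusters for which a point $x$ is covered by $\C$ but not
by $\C'$. Such a cluster has a kernel box containing $x$, and each box lies in
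one kernel. So the count is at most $n$, and it is $0$ outside the union. Now
let $x\notin Y$ be covered, and choose $B\ni x$ with $\rho(B)$ maximal. In round
$\rho(B)$, exactly the cluster of $B$ counts. In later rounds no kernel box
contains $x$. In earlier rounds, a kernel box containing $x$ is adjacent to $B$,
which puts $B$ into $\C'$. So the count is $1$, and the error in~(i) is at most
$n\Vol(Y)\le\Lambda^{-3}U$.

Building the buckets takes time $\Ot(ndR_0)$. Each round needs $\Oh(q)$ passes
over all buckets, to propagate minima and to mark neighbors, and a pass takes
time $\Oh(nR_0)$.
\end{proof}

\paragraph{From boxes to words}
A \emph{discrete box} is a product of intervals of integers.

\begin{lem}\label{lem:encode}
For all positive integer constants $c$ and $q$ there is a constant $g\ge2$ such
that for every $d'\le d$ there is a random injective map $\varphi$ from
$\{0,\dots,\Lambda^c\}^{d'}$ to words of length $g$ with the following property.
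Let $Z$ be a discrete box in this domain with $|Z|\le\Lambda^c$. With
probability at least $1-\Lambda^{-c}$, the set $\varphi(Z)$ is a union of at
most $\Lambda^{1/q}$ products $A_1\times\dots\times A_g$ with all
$|A_r|\le\Lambda^{1/q}$. These are found in time
$d^{\Oh(1)}\Ot(\Lambda^{2/q})$.
\end{lem}
\begin{proof}
Let $p=q(2c+2)$, $b=4^p$ and $g=b^p$. Add an independent uniform shift from
$\{0,\dots,b-1\}$ to each coordinate, and write the results in base $b$ with a
fixed number of digits. Assign each digit position of each coordinate
independently to one of $g$ groups. The $r$-th letter of $\varphi(z)$ is the
string of the digits in group $r$.

A \emph{piece} is a set obtained by restricting each digit to a subset of its
values. Consider a side of $Z$ with $\ell$ elements. If $\ell\le b$, the shifted
side is one piece, except that it consists of two pieces with probability
$(\ell-1)/b$. If $b^{k-1}<\ell\le b^k$ with $k\ge2$, it splits into at most $2k$
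pieces: remove the incomplete blocks at both ends, drop the last digit, and
recurse. Since $1+2^p(\ell-1)/b\le\ell$ and $(2k)^p\le b^{k-1}$, in both cases
the $p$-th moment of the number of pieces is at most $\ell$. By independence,
$Z$ splits into $P$ pieces with $\Ex[P^p]\le|Z|$. Hence $P>\Lambda^{1/q}$ has
probability at most $\Lambda^{c-p/q}=\Lambda^{-c-2}$.

Fix the shifts and a piece that allows $s_i\le b$ values at digit position $i$.
Its image is a product $A_1\times\dots\times A_g$ with
\[
\Ex[|A_r|^p]=\prod_i\Big(1+\frac{s_i^p-1}{g}\Big)\le\prod_is_i\le\Lambda^c .
\]
So $|A_r|>\Lambda^{1/q}$ also has probability at most $\Lambda^{-c-2}$. A union
bound over $1+g\Lambda^{1/q}\le\Lambda^2$ events finishes the proof.
\end{proof}

\begin{lem}\label{lem:grid}
Let $q,K\ge2$ be integer constants, $L=\Lambda^{K+5}$ and
$\Lambda^{-2}\le\delta<1$. Suppose we are given at most $n$ discrete boxes $B_i$
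in $\{L,\dots,\Lambda^{2K+6}\}^d$. Let the $j$-th side of $B_i$ have
$L\ell_{ij}$ elements, and assume $\sum_j|\ln\ell_{ij}|\le K\ln\Lambda$ for all
$i$. Then $W=|\bigcup_iB_i|/L^d$ can be computed up to an error of
$\delta W+\Lambda^{-4}$, with probability at least $0.9$, in time
$d^{\Oh(1)}\Ot(\Lambda^{3/q}\MM(1/\delta,n))$.
\end{lem}
\begin{proof}
\emph{Folding.} For $\theta\in\{0,\dots,L-1\}^d$ let $F(\theta)$ be the number
of points of the union that are congruent to $\theta$ modulo $L$. Then $W$ is
the mean of $F$. Let $\|\cdot\|$ denote the $L^2$-norm for the uniform
distribution. A side with $L\ell$ elements meets a random residue class in
$\lfloor\ell\rfloor$ or $\lceil\ell\rceil$ points, and in $\ell$ points on
average. The second moment of this number is at most $1$ for $\ell\le1$, and at
most $\ell^2+\ell-1\le\ell^3$ for $\ell>1$. Multiplying over the coordinates and
summing the norms over the boxes gives
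$\|F\|\le n\Lambda^{3K/2}\le\Lambda^{2K}$.

\emph{A signed sum of grids.} Draw $M=d^2\lceil\Lambda^{1/q}\rceil$ independent
uniform points $\theta^1,\dots,\theta^M$ from $\{0,\dots,L-1\}^d$. For
$0\le u\le v\le d$ consider the coordinates $u+1,\dots,v$. Let $P_{uv}$ be the
uniform distribution on these coordinates, and let $Q_{uv}$ be the empirical
distribution of the $\theta^m$ on them. In particular $P_{uu}=Q_{uu}=1$. For
$u<v$ let
\[
D_{uv}=P_{u,u+1}\otimes Q_{u+1,v}-Q_{uv}.
\]
Telescoping gives $P_{0v}=Q_{0v}+\sum_{u<v}P_{0u}\otimes D_{uv}$. Put
$a=2q(2K+5)$ and apply this identity $a$ times:
\begin{equation}\label{eq:expand}
\begin{split}
P_{0d}={}&\sum_{k=0}^{a-1}\ \sum_{0\le u_1<\dots<u_k<d}
Q_{0u_1}\otimes D_{u_1u_2}\otimes\dots\otimes D_{u_kd}\\
&+\sum_{0\le u_1<\dots<u_a<d}
P_{0u_1}\otimes D_{u_1u_2}\otimes\dots\otimes D_{u_ad}.
\end{split}
\end{equation}
The term for $k=0$ is $Q_{0d}$.

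Write $\nu(f)$ for the integral of $f$ against a signed measure $\nu$. Say that
a random $\nu$ has \emph{gain} $\gamma$ if $\Ex[\nu(f)^2]\le\gamma\|f\|^2$ for
all $f$. If $\nu$ and $\nu'$ are independent with gains $\gamma$ and $\gamma'$,
then $\nu\otimes\nu'$ has gain $\gamma\gamma'$. Indeed, conditioning on $\nu'$
gives
\[
\Ex[(\nu\otimes\nu')(f)^2]\le\gamma\,\Ex_x\Ex[\nu'(f(x,\cdot))^2]
\le\gamma\gamma'\|f\|^2 .
\]
The measure $P_{0u}$ has gain $1$. If $\bar f$ is the average of $f$ over
coordinate $u+1$, then $D_{uv}(f)=\frac1M\sum_m(\bar f-f)(\theta^m)$. The
summands are independent with mean zero, and $\|\bar f-f\|\le\|f\|$. So $D_{uv}$
has gain $1/M$. Factors on disjoint sets of coordinates are independent. Hence
the second line of~\eqref{eq:expand}, applied to $F$, has root mean square at
most $d^aM^{-a/2}\|F\|\le\Lambda^{-5}$. With probability at least
$1-\Lambda^{-2}$ its absolute value is at most $\Lambda^{-4}$, and we drop it.

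Expanding each $D_{uv}$ turns the first line of~\eqref{eq:expand} into a signed
sum of at most $\Gamma=(2d)^a$ \emph{grids} $\nu$. A grid is a product of at
most $2a$ factors of the form $Q_{uv}$ with $u<v$ or $P_{u,u+1}$. Each grid
satisfies $\nu(F)\ge0$ and $\Ex[\nu(F)]=W$. So $\sum_\nu\nu(F)\le100\Gamma W$
with probability at least $0.99$, and it suffices to approximate each $\nu(F)$
with relative error $\delta/(100\Gamma)$.

\emph{The word graph of a grid.} Let $I_1,I_2,\dots$ be the coordinate intervals
of the factors of $\nu$. If factor $s$ is a $Q_{uv}$, define for $m\in[M]$
\[
Z_{ism}=\{z\in\Z^{I_s}:\theta^m|_{I_s}+Lz\in B_i|_{I_s}\}.
\]
If it is a $P_{u,u+1}$, allow only $m=1$ and let $Z_{is1}=B_i|_{I_s}$. By the
definition of $F$, the value $\nu(F)$ equals the cardinality of
\begin{equation}\label{eq:set}
\bigcup_i\ \prod_s\ \bigcup_m\ \big(\{m\}\times Z_{ism}\big),
\end{equation}
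divided by $M$ for each factor of the first kind and by $L$ for each factor of
the second kind.

Over all grids there are at most $\Lambda^6$ different sets $Z_{ism}$. Each is a
discrete box in the domain of Lemma~\ref{lem:encode} for $c=2K+6$. Those of the
first kind have expected size $\prod_{j\in I_s}\ell_{ij}\le\Lambda^K$, and those
of the second kind have size at most $\Lambda^{2K+5}$. By Markov's inequality,
all have size at most $\Lambda^c$ with probability at least $0.99$. Draw one map
$\varphi$ for each possible factor. With probability at least $0.99$, all
$Z_{ism}$ then decompose as in Lemma~\ref{lem:encode}.

For each box $i$ we build a chain of segments, one per factor $s$. Segment $s$
joins its two end vertices by one path of length $g$ for each $m$ and each
product $A_1\times\dots\times A_g$ of $\varphi(Z_{ism})$. The $r$-th step of
this path has one parallel edge with the letter $(m,y)$ for each $y\in A_r$. All
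chains share their first and their last vertex. The resulting word graph has
depth at most $2ag$ and $\Oh(nM\Lambda^{2/q})=\Oh(nd^2\Lambda^{3/q})$ edges. Its
words are in bijection with the set~\eqref{eq:set}. We count them by
Lemma~\ref{lem:words}, taking medians so that all $\Gamma$ counts are accurate
with probability at least $0.99$. As $\Gamma=d^{\Oh(1)}$, the runtime is as
claimed.
\end{proof}

We can now put the four steps together.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix an integer $q\ge\max\{2,7/\eta\}$ and let $K=288q^2+3$. Scale the input so
that the largest box has volume $1$. Discard all boxes of volume below
$\Lambda^{-2}$, which changes $U\ge1$ by at most $\ee/100$. Apply
Lemma~\ref{lem:cluster}. By~(i), it remains to estimate the two sums
$\sum_\C U(\C)$ and $\sum_\C U(\C')$ for each of the $R$ rounds. By~(ii), each
of these sums is at most $2U$.

Consider one such sum. To each of its families apply the volume-preserving
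diagonal map that gives $B_\C$ the side lengths $\Vol(B_\C),1,\dots,1$. Then
translate the families apart along the first axis. We get at most $n$ boxes
whose union has the desired sum as its volume. By~(iii), each of them satisfies
$\sum_j|\ln\ell_j|\le(K-1)\ln\Lambda$. On each axis, contract the gaps that are
not covered by the projection of any box. After a translation, all coordinates
lie in $[1,1+n\Lambda^K]$.

Now round all coordinates up to multiples of $1/L$, where $L=\Lambda^{K+5}$. All
sides have length at least $\Lambda^{-K}$ and all boxes have volume at most $1$.
So the volume of the union changes by at most
$n\big((1+\Lambda^{-5})^d-(1-\Lambda^{-5})^d\big)\le\Lambda^{-4}$, and
$\sum_j|\ln\ell_j|$ stays below $K\ln\Lambda$. Multiplying by $L$ gives an
instance of Lemma~\ref{lem:grid}. We solve it with $\delta=\ee/(20R)$ and take
medians.

Since $R\le\Lambda$, the total error is at most
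\[
2R\,(2\delta U+3\Lambda^{-4})+\Lambda^{-3}U+\ee/100\le\ee U/2,
\]
which is a relative error of at most $\ee$ for the original input. The runtime
is
\[
d^{\Oh(1)}\,\Ot\big(R\Lambda^{3/q}\MM(R/\ee,n)\big)
=d^{\Oh(1)}\,\Ot\big(\Lambda^{6/q}\MM(1/\ee,n)\big).\qedhere
\]
\end{proof}

\subsection{Very high dimensions}

Theorem~\ref{thm:main} does not help when $d$ is a large power of $n/\ee$. In
that range we use the dominance product of Matou\v{s}ek~\cite{Mat}: for real
$p\times p$ matrices $X$ and $Y$, all numbers $|\{j:X_{ij}\le Y_{jk}\}|$ can be
computed in time $p^{(3+\omega)/2+o(1)}=\Oh(p^{2.7})$. Call a subset of $[0,1)$
an \emph{arc} if it is an interval modulo $1$. The indicator function of an
interval or an arc is a constant plus the difference of two threshold functions.
So for any $p\le d$, splitting into blocks lets us test $n_1$ points against
$n_2$ products of intervals or arcs in time
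\begin{equation}\label{eq:dom}
\Oh\big((n_1+p)(n_2+p)\,d/p^{0.3}\big).
\end{equation}
We combine this with the sampling scheme of~\cite{MVC}, in which each point is
charged to only one of the boxes that contain it.

\begin{theorem}\label{thm:high}
An $\ee$-approximation of $U$ can be computed with probability at least
$\frac34$ in time $\Oh(nd\,\ee^{-2}p^{-0.06}\log 2n)$, where
$p=\min\{n,d,\lfloor1/\ee\rfloor\}$.
\end{theorem}
\begin{proof}
In time $\Oh(nd)$, the algorithm of~\cite{BF} finds $\bar U\in[U,2U]$ with
probability at least $0.99$. Assume that it does. Let $N=\lceil100/\ee^2\rceil$,
and draw $u^1,\dots,u^N$ and $v^1,\dots,v^n$ independently and uniformly from
$[0,1)^d$. Let $\psi_i$ map the unit cube onto $B_i$ by scaling and translating
the axes. The points $x_{im}=\psi_i((u^m+v^i)\bmod1)$ are pairwise independent.
Activate each $x_{im}$ independently with probability $\Vol(B_i)/\bar U$. Let
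$S$ be the number of active points $x_{im}$ that lie in no $B_{i'}$ with $i'<i$.
Then $\Ex[S]=NU/\bar U\ge N/2$ and $\mathrm{Var}[S]\le\Ex[S]$. Hence $S\bar U/N$
is an $\ee$-approximation with probability at least $0.98$.

For a group of consecutive boxes, call an active point of one of these boxes a
\emph{survivor} if it lies in no earlier box of the group. Every group has at
most $N$ survivors in expectation. We start with groups of
$\beta=\lceil p^{0.2}\rceil$ boxes. For $i'<i$ in the same group, the condition
$x_{im}\in B_{i'}$ says that $u^m$ lies in a product of arcs that does not
depend on $m$. There are at most $n\beta$ such products. By~\eqref{eq:dom}, all
survivors are identified in time $\Oh(n\beta Nd/p^{0.3})$. Writing down their
coordinates takes expected time $\Oh(nNd/\beta)$.

Now merge neighboring groups along a balanced binary tree. At each merge, test
the survivors of the right group against the boxes of the left group,
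using~\eqref{eq:dom} with block size $\beta$. Each level of the tree takes
expected time $\Oh(nNd/\beta^{0.3})$, and the root yields $S$. We abort if the
runtime exceeds $100$ times the bound on its expectation.
\end{proof}

\begin{cor}\label{cor:all}
For every $c>0$ there is a $\gamma>0$ such that, for $\ee=n^{-c}$ and all $d$,
KMP can be $\ee$-approximated in time $\Oh(n^{1-\gamma}d/\ee^2)$.
\end{cor}
\begin{proof}
For small enough $\eta$, Theorem~\ref{thm:main} gives runtime
$\Oh(d^Cn^{1-2\gamma'}/\ee^2)$ for some $\gamma'>0$. Use it if
$d\le n^{\gamma'/C}$, and use Theorem~\ref{thm:high} otherwise.
\end{proof}

\section{Unions of subcubes}\label{sec:dnf}

In this section we turn to DNF formulas. We assume that all terms are
satisfiable and nonempty, and that each of the $d$ variables occurs. The
assignments that satisfy a term form an affine subspace of $\F_2^d$. The gain
comes from the well-known fact that such a subspace is either small or has a
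small Fourier support.

\begin{lem}\label{lem:affine}
Let $X$ be the union of $n$ affine subspaces of $\F_2^D$, each given by a point
and a basis. A $\delta$-approximation of $|X|$ can be computed with probability
at least $0.9$ in time $(D+\log(n/\delta))^{\Oh(1)}(n/\delta+1/\delta^2)$.
\end{lem}
\begin{proof}
Let $X_k$ consist of the points of $X$ that satisfy $k$ independent uniformly
random affine equations, and let $w_k$ be $2^k$ times the indicator of $X_k$.
These weights are pairwise independent. So Lemma~\ref{lem:level} applies with
$\kappa=D$, $H=1$ and $N=\Oh(\delta^{-2})$. It remains to list $X_k$, which is
again a union of at most $n$ affine subspaces $A_i$. Let $c(x)$ be the number of
$A_i$ that contain $x$.

Choose $\ell$ with $2N\le2^\ell<4N$ and a uniformly random linear map
$h\colon\F_2^D\to\F_2^\ell$. For $j\in[D]$ and $b\in\F_2$ we compute the table
\[
T_{jb}(y)=\sum_{x:\ h(x)=y,\ x_j=b}c(x),\qquad y\in\F_2^\ell .
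\]
The contribution of $A_i$ is a multiple of the indicator function of the affine
subspace $h(A_i\cap\{x_j=b\})$. If this is nonempty, Gaussian elimination writes
it as $y_0+V$. The Walsh--Hadamard transform of its indicator is
$|V|(-1)^{\xi\cdot y_0}$ for $\xi\in V^\perp$ and zero elsewhere. One of $V$ and
$V^\perp$ has at most $2^{\ell/2}=\Oh(1/\delta)$ elements. In the first case we
add the contribution to the table directly. In the second case we add its
transform to an auxiliary table, which we transform back once at the end.

Exactly one point of $X_k$ is mapped to $y$ if and only if, for every $j$,
exactly one of $T_{j0}(y)$ and $T_{j1}(y)$ is nonzero. The tables then reveal
this point $x$ and $c(x)$. If $|X_k|\le N$, each point is found in this way with
probability at least $\frac12$. So $\lceil\log_2(100N)\rceil$ repetitions find
all points with probability at least $0.99$. We report failure unless the values
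$c(x)$ of the distinct points found add up to $\sum_i|A_i|$.
\end{proof}

\begin{theorem}\label{thm:dnf}
Let $\Phi$ be a DNF formula with $n$ terms and $|\Phi|$ literal occurrences. An
$\ee$-approximation of its number of satisfying assignments can be computed with
probability at least $\frac34$ in time $\Ot(|\Phi|+n/\ee+1/\ee^2)$.
\end{theorem}
\begin{proof}
View a term as a box with the side $[0,2]$ for each free variable and the side
$[0,1]$ or $[1,2]$ for each fixed variable. Then $U$ is the number of satisfying
assignments. Apply Lemma~\ref{lem:cluster} with $q=\lfloor\log_2\Lambda\rfloor$.
There is at most one nonzero gap per coordinate, and the bucket of a term is
determined by which of its fixed variables are cut. So this takes time
$\Ot(|\Phi|)$ and gives $R=\Ot(1)$ rounds. Let $I_\C$ be the set of free
variables of $B_\C$. By~(iii), the set of free variables of each term in $\C$
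differs from $I_\C$ in at most $r=\Oh(\log^3\Lambda)$ elements. By~(i) and~(ii),
it suffices to estimate each of the $2R$ sums $S=\sum_\C U(\C)$ or
$S=\sum_\C U(\C')$ with an error of at most $\delta S+\Lambda^{-3}U$, where
$\delta=\ee/(20R)$. We describe the first case; the second is identical.

Let $s$ be the largest number of free variables of a term, so that $2^s\le U$.
Put $k=\max\{0,\,s-r-\lceil10\log_2\Lambda\rceil\}$. If $k>0$, then
$2^{k+r}\le\Lambda^{-10}U$. Discard the clusters with $|I_\C|<k$, which changes
$S$ by at most $n\Lambda^{-10}U$. For the other clusters let
$m_\C=|I_\C|-k=\Ot(1)$, and let $\alpha_\C\colon\F_2^{m_\C}\to\F_2^{I_\C}$ be an
independent uniformly random affine map. If $k=0$, take the identity instead.
Let $X_\C$ be the set of pairs $(y,z)$, with $z$ an assignment to the variables
outside $I_\C$, such that $(\alpha_\C(y),z)$ satisfies a term of $\C$.

We claim that $2^k\sum_\C|X_\C|$ is close to $S$. For $k=0$ the two are equal.
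For $k>0$ the points $\alpha_\C(y)$ are uniform and pairwise independent, and
each has at most $n2^r$ extensions $z$. Hence $2^k|X_\C|$ has mean $U(\C)$ and
variance at most $n2^{k+r}U(\C)$. The total variance is at most
$2n\Lambda^{-10}U^2$, so the deviation is at most $\Lambda^{-4}U$ with
probability at least $0.99$.

Append the number of the cluster to the elements of $X_\C$. The disjoint union
$X$ of the $X_\C$ is then a union of at most $n$ affine subspaces, one per term.
For a term of width $w$, the vector $y$ is subject to at most $r$ equations, and
$z$ has at most $w+r$ coordinates, at most $r$ of which are free. So the
subspace has dimension $\Ot(1)$. We find a point and a basis in time $\Ot(w)$,
drawing only those rows of $\alpha_\C$ that are needed. Since
$|X|\le2^{\Ot(1)}$, a random linear map to $\F_2^D$ with a suitable $D=\Ot(1)$
is injective on $X$ with probability at least $0.99$. Applying it to all
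subspaces takes time $\Ot(|\Phi|)$. Now Lemma~\ref{lem:affine} approximates
$|X|$ in time $\Ot(n/\ee+1/\ee^2)$. Taking medians makes all $2R$ estimates
accurate simultaneously.
\end{proof}

\section{Discussion and open problems}

\begin{table}[ht]
\centering\small
\begin{tabular}{lll}
\hline\hline
\textbf{Objects}&\textbf{Previous bound}&\textbf{This paper}\\
\hline
bodies given by oracles&$\Theta(n/\ee^2)$ \cite{KLM,BF,BLNRW}&--\\
boxes, $d$ constant&$\Ot(n+\ee^{-2})$ \cite{BLNRW}&--\\
boxes, $\log n\le d\le(n/\ee)^{o(1)}$&$\Oh(nd/\ee^2)$ \cite{BF}&
$\MM(1/\ee,n)^{1+o(1)}$\\
boxes, any $d$, $\ee=n^{-c}$&$\Oh(nd/\ee^2)$ \cite{BF}&
$\Oh(n^{1-\gamma}d/\ee^2)$\\
DNF formulas&$\Oh(|\Phi|/\ee^2)$ \cite{KLM,BHS}&
$\Ot(|\Phi|+n/\ee+\ee^{-2})$\\
\hline\hline
\end{tabular}
\caption{Runtimes for approximating the volume of a union.}
\label{tab:results}
\end{table}

The factor $1/\ee^2$ per body is unavoidable for general oracles, but it can be
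avoided for boxes in every dimension. Table~\ref{tab:results} compares the old
and the new bounds.

The main open question is whether KMP can be approximated in time
$d^{\Oh(1)}(n+\ee^{-2})^{1+o(1)}$. For DNF formulas, Theorem~\ref{thm:dnf}
attains this when $n\le1/\ee$. We have neither such an algorithm in general nor
a lower bound that excludes it. The only step of our main algorithm that exceeds
this time is the computation of the tables in Lemma~\ref{lem:list}. On the other
hand, by Proposition~\ref{prop:hard} such an algorithm would solve the covering
problem for $n=m^{2t}$ sets in time $n^{1+o(1)}m^{\Oh(1)}$, while the matrix
product needs $n^{5/4}$ even if $\omega=2$. It is also open whether the factor
$d^C$ in Theorem~\ref{thm:main} can be replaced by $d$.

\end{document}
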